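\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\red}{\rtimes_{\mathrm{red}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cl}{Cl}
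\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[The Novikov conjecture and expanders]{The Novikov conjecture, expanders and Hilbert-Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a countable group which coarsely embeds into a Hilbert-Hadamard space has a $\gamma$-element, so that its Baum-Connes assembly map is split injective with arbitrary coefficients. This removes the admissibility hypothesis, the group action and the rationalization from a theorem of Gong, Wu and Yu. It follows from two characterizations that hold for all countable groups. A group has a $\gamma$-element if and only if it contains no weakly embedded expander. Its reduced assembly map is injective with all coefficients if and only if it contains no chain of overlapping expanders that starts at a point and spreads out indefinitely. In particular, the Novikov conjecture holds for every group without weakly embedded expanders.
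\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the Novikov conjecture, an orientation preserving homotopy equivalence between closed manifolds preserves all higher signatures. Operator $K$-theory approaches this problem through the Baum-Connes assembly map
\[
\mu_B\colon \Ktop_*(\Gamma;B)\to K_*(B\red\Gamma),
\]
defined for a countable group $\Gamma$ and a separable $\Gamma$-$C^*$-algebra $B$. If $\mu_\C$ is rationally injective, then the conjecture holds for manifolds with fundamental group $\Gamma$ \cite{BCH}. Kasparov's method is to construct a \emph{$\gamma$-element} (Definition~\ref{defn:gamma}), which makes every $\mu_B$ split injective. This method and its variants have established the Novikov conjecture for groups admitting
\begin{enumerate}
\item a proper isometric action on a Hadamard manifold \cite{Kas}, on a Hilbert space \cite{HK}, or on a weakly geodesic bolic space of bounded geometry \cite{KS};
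\item a coarse embedding into a Hilbert space \cite{Yu,STY,Tu};
\item a coarse embedding into a Banach space with property (H) \cite{KY}, or a coarse embedding of finite complexity in the sense of Tian and Yu \cite{TY}.
\end{enumerate}
Some hypothesis is needed: the recent preprint \cite{OAIa} constructs a group for which $\mu_\C$ is not rationally injective.

Our starting point is a theorem of Gong, Wu and Yu \cite[Theorem~1.1]{GWY}. A \emph{Hilbert-Hadamard space} is a complete CAT(0) space whose tangent cones embed isometrically into Hilbert spaces. It is \emph{admissible} if it is the closure of an increasing union of closed convex finite-dimensional Riemannian manifolds. They proved that $K_*(B\Gamma)\otimes\Q\to K_*(C^*_{\mathrm{red}}\Gamma)\otimes\Q$ is injective whenever $\Gamma$ acts properly and isometrically on an admissible Hilbert-Hadamard space. Later work allows coefficients \cite{Zha} and continuous fields of such spaces \cite{GWXY}, and treats the coarse Novikov conjecture for coarse embeddings into these and related spaces \cite{GWWY,TW}. These extensions are still rational and still assume admissibility. We remove both restrictions.

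\begin{thm}\label{thm:HH}
Suppose that a countable group $\Gamma$ coarsely embeds into a Hilbert-Hadamard space or, more generally, into a complete CAT(0) space whose tangent cones coarsely embed into Hilbert spaces with common control functions. Then $\Gamma$ has a $\gamma$-element, and $\mu_B$ is split injective for every separable $\Gamma$-$C^*$-algebra $B$.
\end{thm}

This contains the theorem of \cite{GWY}, because the orbit map of a metrically proper isometric action is a coarse embedding and $K_*(B\Gamma)\to\Ktop_*(\Gamma;\C)$ is rationally injective \cite[Section~7]{BCH}.

Curvature enters the proof only through a Poincar\'e inequality, and we can say exactly which groups satisfy the conclusion. Fix a proper left-invariant metric $d$ on $\Gamma$; the choice will not matter. We say that $\Gamma$ \emph{contains a weakly embedded expander} if there are finite connected graphs $X_n$ of uniformly bounded degree and with a uniform spectral gap, and uniformly Lipschitz maps $f_n\colon X_n\to\Gamma$, such that $\max_g|f_n^{-1}(g)|/|X_n|\to0$.

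\begin{thm}\label{thm:gamma}
For a countable group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ contains no weakly embedded expander;
\item $\Gamma$ has a $\gamma$-element;
\item the maps $\mu_B$, for separable $B$, have left inverses that are natural with respect to equivariant $*$-homomorphisms.
\end{enumerate}
\end{thm}

Condition (1) is strictly weaker than coarse embeddability into a Hilbert space \cite{AT}. Injectivity without a natural splitting is governed by a finer condition.

\begin{defn}\label{defn:chain}
Let $X$ be a metric space, $r>0$ and $0<\lambda\le1$. A \emph{weight of range $r$} is a finitely supported symmetric probability measure $w$ on $\{(x,y)\in X\times X: d(x,y)\le r\}$. A probability measure $\nu$ on $X$ is \emph{$(r,\lambda)$-expanding} if it is the marginal of such a weight $w$ and
\[
\lambda\Var_\nu(f)\le \cE_w(f):=\sum_{x,y}w(x,y)|f(x)-f(y)|^2\qquad\text{for all }f\colon X\to\R .
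\]
An \emph{$(r,\lambda)$-chain} is a finite sequence $\nu_0,\dots,\nu_k$ of $(r,\lambda)$-expanding measures such that $\nu_0$ is a point mass and $\sum_x\min(\nu_{i-1}(x),\nu_i(x))\ge\lambda$ for $1\le i\le k$. We say that $\Gamma$ \emph{contains an expander chain} if, for some fixed $r$ and $\lambda$, there are $(r,\lambda)$-chains in $\Gamma$ for which $\max_x\nu_k(x)$ is arbitrarily small.
\end{defn}

\begin{thm}\label{thm:inj}
For a countable group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ contains no expander chain;
\item $\mu_B$ is injective for every separable $\Gamma$-$C^*$-algebra $B$;
\item $\mu_B$ is rationally injective for every separable $\Gamma$-$C^*$-algebra $B$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
\begin{enumerate}
\item Every geometrically discrete group of volume preserving diffeomorphisms of a closed manifold, in the sense of \cite{GWY}, has a $\gamma$-element.
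\item The existence of a $\gamma$-element, and the injectivity of assembly with all coefficients, each pass from a countable group to any countable group that coarsely embeds into it.
\item For a lacunary hyperbolic group, $\mu_B$ is injective for every separable $B$.
\end{enumerate}
\end{cor}

Coarse invariance of the existence of a $\gamma$-element was proved by Emerson and Meyer for groups with a finite classifying space \cite{EM}. Gromov's groups containing expanders \cite{Gro} can be taken lacunary hyperbolic \cite{OOS}. Such groups therefore have injective assembly maps but no $\gamma$-element, so Theorems~\ref{thm:gamma} and~\ref{thm:inj} describe different classes. For Gromov's groups, injectivity with certain particular coefficients was shown in \cite{WY,FS}.

We point out two limits of these results. First, Theorem~\ref{thm:inj} concerns all coefficients at once. For a group with an expander chain it decides neither the injectivity of $\mu_\C$ nor the Novikov conjecture. Second, general CAT(0) spaces can contain expanders \cite{Kon}, and we do not know whether a group acting properly on such a space can contain an expander chain.

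The proofs use the following tools.
\begin{enumerate}
\item The algebra of Higson, Kasparov and Trout \cite{HKT}. In \cite{GWY} its construction is adapted to the curved space. We apply it instead to the regular representation $\ell^2(\Gamma)$, where Bott periodicity is available, and let the \emph{inner product} vary from point to point. Working with measures on $\Gamma$ rather than with the ambient space goes back to Kasparov and Skandalis \cite{KS}.
\item Convex duality. The conditions that make the Bott homomorphism almost invariant are affine inequalities in the inner product. Where they have no solution, a separating hyperplane yields an expanding measure. Tessera \cite{Tes} and Ostrovskii \cite{Ost} used such duality for coarse embeddings into Hilbert spaces. Here we apply it at each point of $\ell^2(\Gamma)$ separately and glue the solutions.
\item Ghost projections, for the converse implications. These go back to Higson, Lafforgue and Skandalis \cite{HLS}. The idea of moving a $K$-theory class along a tower of expanders is used in the counterexamples \cite{OAIa,OAIb}.
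\end{enumerate}

Section~\ref{sec:prelim} collects known facts. In Section~\ref{sec:measures} we bound expanding measures in Hilbert-Hadamard spaces. Section~\ref{sec:algebra} introduces a proper $C^*$-algebra, Section~\ref{sec:forms} constructs the varying inner products, and Section~\ref{sec:bott} studies the resulting Bott homomorphisms. Section~\ref{sec:ghost} contains the obstructions, and Section~\ref{sec:proof} proves the main theorems. Two geometric statements are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is a countable group with a proper left-invariant metric $d$, and $\Ball(x,R)$ denotes a closed ball. Tensor products are minimal. We write $S=C_0(-1,1)\subset C_0(\R)$, with the trivial action.

\subsection{$KK$-theory}
The Rips complex $P_r$ is the space of probability measures on $\Gamma$ whose support has diameter at most $r$. It is a locally finite, proper and cocompact $\Gamma$-complex, and
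\[
\Ktop_*(\Gamma;B)=\varinjlim_r KK^\Gamma_*(C_0(P_r),B)
\]
(see \cite{KS}). The map $\mu_B$ is natural with respect to $KK^\Gamma$-classes, and it lifts naturally to the $K$-theory of the maximal crossed product.

A $\Gamma$-$C^*$-algebra is \emph{proper} if it is an equivariant $C_0(X)$-algebra for a locally compact proper $\Gamma$-space $X$. A class in $KK^\Gamma(B,B')$ is a \emph{weak equivalence} if it is invertible in $KK^H$ for every finite subgroup $H$.

\begin{defn}[cf.\ \cite{Kas,CEO}]\label{defn:gamma}
A \emph{$\gamma$-element} is a class in $KK^\Gamma(\C,\C)$ that factors through a separable proper $\Gamma$-$C^*$-algebra and restricts to $1\in KK^H(\C,\C)$ for every finite subgroup $H$.
\end{defn}

\begin{thm}\label{thm:known}
Let $B$, $B'$ and $J$ be separable $\Gamma$-$C^*$-algebras, with $J$ proper.
\begin{enumerate}
\item The map $\mu_J$ is bijective \cite[Theorem~13.1]{GHT}.
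\item A weak equivalence from $B$ to $B'$ induces an isomorphism $\Ktop_*(\Gamma;B)\to\Ktop_*(\Gamma;B')$ \cite{CEO,MN}.
\item A weak equivalence from $B$ to $B'$ induces an isomorphism $KK^\Gamma(J,B)\to KK^\Gamma(J,B')$ \cite[Sections~4 and~7]{MN}.
\end{enumerate}
\end{thm}

The next lemma is a version of a standard construction (cf.\ \cite{HK}). We include a proof because we need its last assertion.

\begin{lem}\label{lem:asymp}
Let $J$ be a separable $\Gamma$-$C^*$-algebra and let $(\varphi^s\colon S\to J)_{s\ge1}$ be a pointwise continuous family of $*$-homomorphisms with $g\varphi^s(f)-\varphi^s(f)\to0$ for all $g\in\Gamma$ and $f\in S$. There is a class $\eta\in KK^\Gamma(S,J)$ with the following property. If $H$ is a finite subgroup and $(\psi^s)_{s\ge s_0}$ is a pointwise continuous family of $H$-equivariant $*$-homomorphisms with $\psi^s(f)-\varphi^s(f)\to0$ for all $f$, then $\res_H\eta=[\psi^s]$.
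\end{lem}

\begin{proof}
Put $J'=C_0(\R)\otimes J$. Let $e\in M_2((C_0(\R)\otimes S)^+)$ be the Bott projection, with scalar part $e_\infty$. Choose $s_k\to\infty$ such that the projections $p_k=(\id\otimes\varphi^{s_k})(e)$ satisfy $\|p_{k+1}-p_k\|\to0$. On the Hilbert module $\ell^2(\N)\otimes(J'^+)^2$, let $p=\bigoplus p_k$ and let $V$ be the backward shift. The operators $[p,V]$ and $gp-p$ are compact. So $T=pVp+1-p$ is unitary and invariant modulo compact operators, and defines a class in $KK^\Gamma(\C,J'^+)$. Its image in $KK^\Gamma(\C,\C)$ is $[e_\infty]$. Let $\eta$ correspond to $[T]-[e_\infty]\in KK^\Gamma(\C,J')$ under Bott periodicity.

Given $(\psi^s)$, take $k_0$ large and replace $p_k$ by $p'_k=(\id\otimes\psi^{s_{\max(k,k_0)}})(e)$. This is a compact perturbation of $T$, and we may assume $\|p'_{k+1}-p'_k\|<1/2$ for all $k$. The new operator is $H$-invariant and surjective, and its kernel is isomorphic to the range of $p'_{k_0}$. Hence $\res_H\eta=[\psi^{s_{k_0}}]$, and $[\psi^s]$ does not depend on $s$.
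\end{proof}

\subsection{Metric geometry}
A map $f$ between metric spaces is a \emph{coarse embedding} if $\rho_-(d(x,y))\le d(f(x),f(y))\le\rho_+(d(x,y))$ for non-decreasing \emph{control functions} $\rho_\pm$ with $\rho_-(t)\to\infty$.

Let $X$ be a complete CAT(0) space and $b\in X$. We use the following facts from \cite[Chapters~II.2 and~II.3]{BH}. The logarithm $\log_b$ from $X$ to the tangent cone $T_bX$ is $1$-Lipschitz, and
\begin{equation}\label{eq:cosine}
d(\log_by,\log_bz)^2=d(b,y)^2+d(b,z)^2-2d(b,y)d(b,z)\cos\angle_b(y,z).
\end{equation}
If $c$ is the unit speed geodesic from $b$ to $z$, then the right derivative of $d(c(t),y)^2$ at $0$ is $-2d(b,y)\cos\angle_b(y,z)$. Finally, for a finitely supported probability measure $\nu$, the strongly convex function $x\mapsto\sum_y\nu(y)d(x,y)^2$ attains its minimum, at the \emph{barycenter} of $\nu$.

\section{Expanding measures and Hilbert-Hadamard spaces}\label{sec:measures}

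In this section we show that expanding measures on a Hilbert-Hadamard space cannot spread out. Define the \emph{radius} of a finitely supported probability measure on a metric space $X$ by
\[
\rad\nu=\inf_{x\in X}\Big(\sum_y\nu(y)d(x,y)^2\Big)^{1/2}.
\]
We call $X$ \emph{expander-free} if, for all $r$ and $\lambda$, its $(r,\lambda)$-expanding measures have bounded radius.

\begin{lem}\label{lem:basic}
Let $\nu$ be $(r,\lambda)$-expanding on $X$, and put $\sigma=r/\sqrt\lambda$.
\begin{enumerate}
\item Every $1$-Lipschitz map from $X$ to a Hilbert space has variance at most $\sigma^2$ with respect to $\nu$.
\item If $\nu(\Ball(x,R))\ge c>0$, then $\rad\nu\le R+2\sigma/\sqrt c$.
\item Some ball of radius $2\rad\nu$ has measure at least $1/2$.
\item If $f$ sends pairs at distance at most $r$ to pairs at distance at most $r'$, then $f_*\nu$ is $(r',\lambda)$-expanding.
\end{enumerate}
\end{lem}

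\begin{proof}
For (1), sum the defining inequality over coordinates. For (2), the mean $m$ of $d(x,\cdot)$ satisfies $m\le R+\sigma/\sqrt c$ by (1), and $\rad\nu\le m+\sigma$. Part (3) is Markov's inequality. For (4), push the weight forward.
\end{proof}

Balls of a given radius in $\Gamma$ have the same finite cardinality. So (2) and (3) show that \emph{a family of $(r,\lambda)$-expanding measures on $\Gamma$ has bounded radius if and only if the numbers $\max_x\nu(x)$ are bounded away from zero}. In particular, an expander-free group contains no expander chain. Proposition~\ref{prop:weak} shows that $\Gamma$ is expander-free if and only if it contains no weakly embedded expander.

\begin{lem}\label{lem:pullback}
Let $f\colon X\to X'$ be a coarse embedding with control functions $\rho_\pm$. If the $(\rho_+(r),\lambda)$-expanding measures on $X'$ have radius at most $R'$, then the $(r,\lambda)$-expanding measures on $X$ have radius bounded in terms of $\rho_-$, $r$, $\lambda$ and $R'$.
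\end{lem}

\begin{proof}
By Lemma~\ref{lem:basic}(3) and (4), some ball of radius $2R'$ has $f_*\nu$-measure at least $1/2$. The diameter of its preimage is bounded in terms of $\rho_-$ and $R'$. Now apply Lemma~\ref{lem:basic}(2).
\end{proof}

The following barycenter argument is that of Wang \cite{Wan}, Gromov \cite{Gro}, and Izeki and Nayatani \cite{IN}.

\begin{prop}\label{prop:CAT0}
A complete CAT(0) space whose tangent cones coarsely embed into Hilbert spaces with common control functions is expander-free.
\end{prop}

\begin{proof}
Let $\nu$ be $(r,\lambda)$-expanding, with barycenter $b$. Differentiating along the geodesic from $b$ to a point $z\ne b$ gives $\sum_y\nu(y)d(b,y)\cos\angle_b(y,z)\le0$. Multiply by $\nu(z)d(b,z)$, sum over $z$, and use \eqref{eq:cosine} to obtain
\[
2(\rad\nu)^2\le\sum_{y,z}\nu(y)\nu(z)\,d(\log_by,\log_bz)^2\le4\big(\rad\,(\log_b)_*\nu\big)^2 .
\]
The measure $(\log_b)_*\nu$ is $(r,\lambda)$-expanding on $T_bX$. By Lemma~\ref{lem:basic}(1) and Lemma~\ref{lem:pullback}, its radius has a bound independent of $b$ and $\nu$.
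\end{proof}

\section{A proper $C^*$-algebra associated to $\ell^2(\Gamma)$}\label{sec:algebra}

In this section we recall the algebra of \cite{HKT,HK}, in the form given in \cite[Sections~5 and~7]{GWY}, and single out a proper ideal.

Regard $\cH=\ell^2(\Gamma;\C)$ as a real Hilbert space, with $g\delta_x=\delta_{gx}$. Put
\[
\Omega=\cH\times[0,\infty)\subset\cH\oplus\R,
\]
and identify $v\in\cH$ with $(v,0)$. Give $\Omega$ the weakest topology for which the coordinates $v(x)$ and the norm $\|\omega\|$ of $\omega=(v,t)$ are continuous. It is locally compact, Hausdorff and second countable, and the sets $\{\|\omega\|\le R\}$ are compact.

For a finite set $F\subset\Gamma$, let $\xi\mapsto\xi_F$ be the orthogonal projection of $\cH\oplus\R$ onto $V_F=\C^F$. The map
\[
\pi_F\colon\Omega\to V_F\times[0,\infty),\qquad \pi_F(\omega)=(\omega_F,\|\omega-\omega_F\|),
\]
is continuous and proper.

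Write $\Cl$ for the complex Clifford $C^*$-algebra, in which a vector $\xi$ is self-adjoint with $\xi^2=\|\xi\|^2$. We ignore gradings. For $f\in S$, the map $\xi\mapsto f(\xi)\in\Cl(\cH\oplus\R)$ vanishes when $\|\xi\|\ge1$. By polynomial approximation it is uniformly continuous, and we let $m_f$ be its modulus of continuity.

\begin{constr}
Let $j_\omega\colon\Cl(V_F\oplus\R)\to\Cl(\cH\oplus\R)$ be induced by the isometry that fixes $V_F$ and sends $1\in\R$ to the unit vector in the direction of $\omega-\omega_F$. If $\omega=\omega_F$, we define $j_\omega$ only on $\Cl(V_F)$. Let $A_F$ be the algebra of functions $\omega\mapsto j_\omega(a_0(\pi_F\omega))$, where
\[
a_0\in C_0\big(V_F\times[0,\infty),\Cl(V_F\oplus\R)\big),\qquad a_0(\,\cdot\,,0)\in\Cl(V_F).
\]
These algebras increase with $F$. Let $A$ be the closure of their union in the uniform norm. It is a separable $\Gamma$-$C^*$-algebra, with $(ga)(\omega)=g(a(g^{-1}\omega))$. It contains $C_0(\Omega)$ as a non-degenerate central subalgebra of scalar functions. The \emph{Bott homomorphism} is the equivariant $*$-homomorphism
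\[
\beta\colon S\to A,\qquad\beta(f)(\omega)=f(\omega).
\]
\end{constr}

\begin{lem}[cf.\ \cite{HKT}]\label{lem:bott}
The class of $\beta$ is a weak equivalence.
\end{lem}

\begin{proof}
Let $H$ be a finite subgroup and let $F$ be $H$-invariant. Since $V_F$ is a complex representation, $\Cl(V_F)\cong\End(\Lambda V_F)$ equivariantly. Let $\chi$ be the grading operator of $\Lambda V_F$. Sending $1\in\R$ to $(\chi,-\chi)$ identifies $\Cl(V_F\oplus\R)$ with two copies of $\Cl(V_F)$, and hence $A_F$ with $C_0(V_F\times\R,\End(\Lambda V_F))$. Under this identification $\beta(f)(v,t)=f(v+t\chi)$, which is the suspended Thom class of $V_F$. By equivariant Bott periodicity, $\beta\colon S\to A_F$ is a $KK^H$-equivalence.

The algebra $A$ is the limit of a sequence of such nuclear algebras $A_F$. The Milnor sequence (see \cite[Section~2]{MN}) therefore shows that $\beta^*\colon KK^H_*(A,D)\to KK^H_*(S,D)$ is bijective for all separable $D$. Hence $\beta$ is a $KK^H$-equivalence.
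\end{proof}

\begin{constr}
Let $O=\{(v,t)\in\Omega:\|v\|>t\}$. This is the increasing union of the open sets $O_F=\{2\|\omega_F\|^2>\|\omega\|^2\}$. We have $gO_F\cap O_F=\varnothing$ whenever $gF\cap F=\varnothing$, so $\Gamma$ acts properly on $O$. Thus the ideal
\[
J=C_0(O)A
\]
is a proper $\Gamma$-$C^*$-algebra. We write $\iota\colon J\to A$ for the inclusion.
\end{constr}

Let $\cQ$ be the set of quadratic forms on $\cH\oplus\R$ of the type
\[
q(\xi)=q_0(\xi_F)+c\,\|\xi-\xi_F\|^2,
\]
where $F$ is finite, $q_0$ is a positive definite real quadratic form on $V_F$, and $c>0$. This is a $\Gamma$-invariant convex cone. We give it the operator norm topology and write $q^{1/2}$ for the square root of the operator representing $q$. For finitely supported $u\in\cH$, the function $(q,\omega)\mapsto q(\omega-u)$ is continuous on $\cQ\times\Omega$.

\begin{lem}\label{lem:member}
Let $W\subset\Omega$ be open, let $\omega\mapsto q_\omega\in\cQ$ be continuous on $W$, and let $u\in\cH$ be finitely supported. Suppose that $q_\omega(\omega-u)\ge1$ outside a compact subset $L$ of $W$. Then, for $f\in S$, the function $\omega\mapsto f(q_\omega^{1/2}(\omega-u))$, extended by zero outside $W$, belongs to $C_0(W)A$.
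\end{lem}

\begin{proof}
For a single form $q\in\cQ$ and sufficiently large $F$, the function $f(q^{1/2}(\omega-u))$ belongs to $A_F$, with $a_0(v,t)=f(q_0^{1/2}(v-u),\sqrt c\,t)$. Choose finitely many non-negative $\chi_i\in C_c(W)$, supported in a fixed compact neighborhood of $L$, with $\sum\chi_i\le1$ and with equality on $L$. Arrange that $q_\omega$ is close to a single form $q_i$ on $\supp\chi_i$. Then $\sum_i\chi_i(\omega)f(q_i^{1/2}(\omega-u))$ approximates the given function uniformly.
\end{proof}

\section{Fields of quadratic forms}\label{sec:forms}

This section contains the main step. Fix $r>0$ and $0<\eps\le1/8$. We call $(x,y)\in\Gamma\times\Gamma$ an \emph{edge} if $d(x,y)\le r$, allowing $x=y$.

\begin{defn}
Let $U\subset O$ be open and invariant, let $W\subset U$ be open, and let $N\subset U$ be compact. A \emph{field of type $(r,\eps,W,N)$} on $U$ is a continuous equivariant map $U\to\cQ$, $\omega\mapsto q_\omega$, such that for every edge $(x,y)$,
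\begin{align}
q_\omega(\delta_x-\delta_y)&\le\eps^2\big(1+\tfrac12q_\omega(\omega-\delta_x)+\tfrac12q_\omega(\omega-\delta_y)\big)&&\text{if }\omega\in xN,\label{eq:slow}\\
q_\omega(\omega-\delta_x)&\ge4&&\text{if }\omega\in x(N\setminus W).\label{eq:large}
\end{align}
\end{defn}

The fields of a given type form a convex set. The conditions become weaker when $r$ or $N$ decreases, and when $\eps$ or $W$ increases.

\begin{prop}\label{prop:field}
Suppose that $\Gamma$ contains no expander chain. Then there are an invariant open set $U\subset O$ and a compact set $L\subset U$ containing $\{a\in P_r:a(1)>0\}$ with the following property: a field of type $(r,\eps,W,N)$ on $U$ exists for every open $W$ with $L\subset W\subset U$ and every compact $N\subset U$. If $\Gamma$ is expander-free, we may take $U=O$.
\end{prop}

We first find the points where the homogeneous version of \eqref{eq:slow} may have no solution. For a finitely supported function $v$, write $v(f)=\sum_xv(x)f(x)$.

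\begin{defn}
A finitely supported function $v\colon\Gamma\to\R$ is \emph{critical} if there is a weight $w$ of range $r$, with marginal $\nu$, such that
\begin{equation}\label{eq:critical}
\eps^2\sum_x\nu(x)|f(x)-v(f)|^2\le\cE_w(f)\qquad\text{for all }f\colon\Gamma\to\R .
\end{equation}
We call $\nu$ a \emph{witness} for $v$.
\end{defn}

Taking $f=1$ shows that $\sum_xv(x)=1$. The sum on the left of \eqref{eq:critical} equals $\Var_\nu(f)+|\nu(f)-v(f)|^2$, so a witness is $(r,\eps^2)$-expanding. Since $\cE_w(f)\le4\Var_\nu(f)$, we also get
\[
|v(f)|\le|\nu(f)|+(4\eps^{-2}-1)^{1/2}\Var_\nu(f)^{1/2}\le\tfrac2\eps\|f\|_{L^2(\nu)}.
\]
Changing the signs of the values of $f$ yields
\begin{equation}\label{eq:dominate}
\sum_x|v(x)||f(x)|\le\tfrac2\eps\|f\|_{L^2(\nu)}.
\end{equation}

\begin{lem}\label{lem:duality}
Suppose that $\omega\in\Omega$ is not of the form $(v,0)$ with $v$ critical. For every non-empty finite set $F\subset\Gamma$ there is $q\in\cQ$ such that, for all edges $(x,y)\in F\times F$,
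\[
q(\delta_x-\delta_y)<\tfrac{\eps^2}2\big(q(\omega-\delta_x)+q(\omega-\delta_y)\big).
\]
\end{lem}

\begin{proof}
The differences between the right and left sides define a linear map from $\cQ$ to a finite-dimensional space with one coordinate for each edge. Suppose that its image, a convex cone, misses the open positive orthant. By the separation theorem there is a probability measure $w$ on these edges, which we may symmetrize, whose marginal $\nu$ satisfies
\[
\eps^2\sum_x\nu(x)\,q(\omega-\delta_x)\le\sum_{x,y}w(x,y)\,q(\delta_x-\delta_y)\qquad\text{for all }q\in\cQ .
\]
The inequality persists for limits of elements of $\cQ$. For $q(\xi)=\|\xi-\xi_F\|^2+\|\operatorname{Im}\xi_F\|^2$ the right side vanishes, so $\omega=(v,0)$ with $v$ real and supported in $F$. For $q(\xi)=\big(\sum_{x\in F}f(x)\operatorname{Re}\xi(x)\big)^2$ the inequality is \eqref{eq:critical}. Thus $v$ is critical, a contradiction.
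\end{proof}

\begin{lem}\label{lem:overlap}
Let $v$ and $v'$ be critical, with witnesses $\nu$ and $\nu'$. If $\sum_x\min(|v(x)|,|v'(x)|)\ge1/2$, then $\sum_x\min(\nu(x),\nu'(x))\ge\eps^2/32$.
\end{lem}

\begin{proof}
Let $G=\{x:\nu(x)\le\nu'(x)\}$. By \eqref{eq:dominate},
\[
\tfrac12\le\sum_G|v|+\sum_{G^c}|v'|\le\tfrac2\eps\big(\nu(G)^{1/2}+\nu'(G^c)^{1/2}\big)\le\tfrac2\eps\Big(2\sum\min(\nu,\nu')\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
\emph{Step 1: the sets $U$ and $L$.} Let $Z$ be the set of critical functions having a witness that is the last term of an $(r,\eps^2/32)$-chain. If $\Gamma$ is expander-free, let $Z$ instead be the set of all critical functions. In either case $Z$ is invariant, and its elements have witnesses of uniformly bounded radius.

We have $P_r\subset Z$. Indeed, $a\in P_r$ is its own witness, with weight $a\otimes a$, and $\delta_x,\frac12(\delta_x+a),a$ is a chain for $x\in\supp a$.

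By \eqref{eq:dominate}, there is $C\ge1+r$ such that each $v\in Z$ satisfies $\sum_y|v(y)|(1+d(z,y))\le C$ for some $z\in\Gamma$. Let $K$ be the closure in $\ell^1(\Gamma)$ of
\[
\Big\{v\in Z:\sum_y|v(y)|(1+d(1,y))\le C\Big\}.
\]
Since balls in $\Gamma$ are finite, $K$ is compact in $\ell^1(\Gamma)$, and hence in $\Omega$. It lies in $O$, because its elements have sum $1$. It contains every $a\in P_r$ with $a(1)>0$, and $Z\subset\Gamma K$. Put
\[
R=C+6r/\eps,\qquad L=\bigcup_{z\in\Ball(1,R)}zK .
\]

In the expander-free case put $U=O$. Otherwise put
\[
U=\Big\{(v',t)\in O:\ \sum_x\min(|v(x)|,|v'(x)|)>\tfrac12\text{ for some }v\in Z\Big\}.
\]
This set is open and invariant. It contains $K$, and hence $L$, because $\sum\min(|v|,|v'|)\ge1-\|v-v'\|_1$ for $v\in Z$. By Lemma~\ref{lem:overlap}, a witness of a critical function in $U$ can be appended to a chain. So in both cases \emph{every critical function in $U$ belongs to $Z$}.

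\emph{Step 2: a solution at one point.} Let $W$ and $N$ be given, and fix $\omega\in U$. By properness, $\omega\in xN$ for only finitely many $x$. Let $F$ be a non-empty finite set containing the $r$-neighborhoods of these $x$. We find $q\in\cQ$ satisfying \eqref{eq:slow} and \eqref{eq:large} at $\omega$, with strict inequalities.

If $\omega$ is not critical, take $q$ from Lemma~\ref{lem:duality}. The edges $(x,x)$ show that $q(\omega-\delta_x)>0$ for $x\in F$. So a large multiple of $q$ satisfies both conditions.

If $\omega=(v,0)$ is critical, then $v\in Z$, so $v\in zK$ for some $z$. Enlarge $F$ to contain $\supp v$, and put
\[
f=\frac{\eps}{2r}\,d(z,\cdot),\qquad \ell(\xi)=\sum_{y\in F}\big(f(y)-v(f)\big)\operatorname{Re}\xi(y),\qquad q=\ell^2+\frac{\eps^2}4\|\cdot\|^2 .
\]
For an edge $(x,y)$ in $F\times F$ we have $q(\delta_x-\delta_y)\le\eps^2/4+\eps^2/2<\eps^2$, which gives \eqref{eq:slow}. If $\omega\in x(N\setminus W)$, then $\omega\notin xL$, so $d(x,z)>R$. Since $\ell(\omega)=0$ and $|v(f)|\le\eps C/(2r)$,
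\[
|\ell(\omega-\delta_x)|=|f(x)-v(f)|>\frac{\eps}{2r}(R-C)=3 .
\]
This gives \eqref{eq:large}.

\emph{Step 3: gluing.} The sets $xN$ and $x(N\setminus W)$ are compact and form locally finite families in $U$. So every condition imposed at a point sufficiently near $\omega$ is one of the finitely many imposed at $\omega$. The form found in Step~2 therefore satisfies the conditions on a neighborhood of $\omega$. As the conditions are convex, a locally finite partition of unity gives a continuous solution $\omega\mapsto q'_\omega$ on $U$.

Finally, let $c\ge0$ be a cut-off function for the proper action on $U$, so that $\sum_gc(g^{-1}\omega)=1$ and the sum is locally finite. The system of conditions is $\Gamma$-invariant. Hence $q_\omega=\sum_gc(g^{-1}\omega)\,g\cdot q'_{g^{-1}\omega}$ is an equivariant solution.
\end{proof}

\section{Almost invariant Bott homomorphisms}\label{sec:bott}

In this section we turn fields of forms into homomorphisms $S\to J$ and draw the consequences in $K$-theory. By a \emph{family} $\psi\colon S\to D$ over $P_r$ we mean $*$-homomorphisms $\psi_a\colon S\to D$, for $a\in P_r$, that are pointwise continuous in $a$ and satisfy $g\psi_a(f)=\psi_{ga}(f)$.

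\begin{constr}\label{constr:phi}
Let $q$ be a field of type $(r,\eps,W,N)$ on $U$. Assume that $W$ contains the closure of $\{a\in P_r:a(1)>0\}$, and that $y\overline W\subset N$ for all $y\in\Ball(1,r)$. Proposition~\ref{prop:field} provides such data if $\Gamma$ contains no expander chain. For $a\in P_r$ and $f\in S$, choose $x\in\supp a$ and put
\[
\varphi_a(f)(\omega)=\begin{cases}f\big(q_\omega^{1/2}(\omega-a)\big),&\omega\in xW,\\0,&\omega\notin xW.\end{cases}
\]
\end{constr}

\begin{prop}\label{prop:phi}
This formula is independent of $x$ and defines a family $\varphi\colon S\to J$ over $P_r$. Moreover:
\begin{enumerate}
\item if $\supp a$ meets $\Ball(1,r)$, then $\|\varphi_a(f)-\varphi_{\delta_1}(f)\|\le3m_f(6\eps)$;
\item $\iota\circ\varphi$ is homotopic, through families $S\to A$ over $P_r$, to the constant family $\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x\in\supp a$ and $\omega\in xN$. Write $|\xi|=q_\omega(\xi)^{1/2}$ and $p=|\omega-\delta_x|$. For an edge $(x,y)$, condition \eqref{eq:slow} gives $|\delta_x-\delta_y|\le\eps(1+p+|\delta_x-\delta_y|)$, so $|\delta_x-\delta_y|\le2\eps(1+p)$. By convexity, $|a-\delta_x|\le2\eps(1+p)$. As $\eps\le1/8$, we conclude that
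\begin{equation}\label{eq:cases}
|\omega-a|\ge\tfrac54\quad\text{if }p\ge2,\qquad\qquad|a-\delta_x|\le6\eps\quad\text{if }p\le2.
\end{equation}
Together with \eqref{eq:large}, this shows that
\begin{equation}\label{eq:vanish}
q_\omega(\omega-a)>1\qquad\text{for }x\in\supp a\text{ and }\omega\in x(N\setminus W).
\end{equation}

If $x,y\in\supp a$, then $yW\subset xN$. So by \eqref{eq:vanish} the function $f(q_\omega^{1/2}(\omega-a))$ vanishes on $yW\setminus xW$, and likewise on $xW\setminus yW$. Hence $\varphi_a$ is independent of $x$. Also by \eqref{eq:vanish}, the compact set $\{\omega\in x\overline W:q_\omega(\omega-a)\le1\}$ lies in $xW$. Thus $\varphi_a(f)\in J$ by Lemma~\ref{lem:member}. Equivariance is clear. Continuity on the open set $\{a:a(x)>0\}$ holds because $q$ is bounded on $x\overline W$.

By \eqref{eq:cases}, $\|\varphi_a(f)-\varphi_{\delta_x}(f)\|\le m_f(6\eps)$ for $x\in\supp a$. If $x\in\Ball(1,r)$, apply this once to $a$ and twice to $\frac12(\delta_1+\delta_x)$ to obtain (1).

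For (2), note that $\|\omega-a\|^2$ is continuous and proper on the product of $\Omega$ with a compact subset of $P_r$, and vanishes only when $\omega=a$. By the assumption on $W$ and by equivariance, there is $c\ge1$ such that $c\|\omega-a\|^2>1$ whenever $x\in\supp a$ and $\omega\notin xW$. Deform $q_\omega$ linearly to $q_\omega+c\|\cdot\|^2$, and then to $c\|\cdot\|^2$. Property \eqref{eq:vanish} holds throughout, so the formula in Construction~\ref{constr:phi} defines a homotopy of families. The last family is given by $f(\sqrt c\,(\omega-a))$ on all of $\Omega$. Now move $c$ to $1$, and replace $a$ by $sa$ with $s$ going from $1$ to $0$. This homotopy takes values in $A$ and ends at $\beta$.
\end{proof}

\begin{prop}\label{prop:injective}
If $\Gamma$ contains no expander chain, then $\mu_B$ is injective for every separable $\Gamma$-$C^*$-algebra $B$.
\end{prop}

\begin{proof}
Represent an element of $\ker\mu_B$ by $z\in KK^\Gamma_*(C_0(Y),B)$, where $Y=P_{r_0}$. A family $\psi\colon S\to D$ over $Y$ defines an equivariant $*$-homomorphism $C_0(Y)\otimes S\to C_0(Y,D)$, which sends $h\otimes f$ to $a\mapsto h(a)\psi_a(f)$. Its product with $z\otimes1_D$ lies in
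\[
KK^\Gamma_*(C_0(Y)\otimes S,B\otimes D)\cong KK^\Gamma_{*+1}(C_0(Y),B\otimes D).
\]
Let $\psi\cdot z\in\Ktop_{*+1}(\Gamma;B\otimes D)$ be the resulting class. It is natural in $D$ and depends only on the homotopy class of $\psi$. The class $z'=\id_S\cdot z$ is the suspension of the class of $z$. Thus $\mu(z')=0$, and we must show that $z'=0$.

For $n\ge1$, let $\varphi^n$ be a family as in Proposition~\ref{prop:phi}, with $r=r_0+n$ and $\eps=1/(8n)$. Put
\[
E=\Big\{(f,(b_n))\in S\oplus\prod_nJ:\ \|b_n-\varphi^n_{\delta_1}(f)\|\to0\Big\}.
\]
By Proposition~\ref{prop:phi}(1), $\varphi^n_a(f)-\varphi^n_{\delta_1}(f)\to0$ uniformly for $a$ in compact subsets of $Y$. In particular $g\varphi^n_{\delta_1}(f)-\varphi^n_{\delta_1}(f)\to0$. Hence $E$ is a separable $\Gamma$-$C^*$-algebra, and $\Phi_a(f)=(f,(\varphi^n_a(f))_n)$ is a family $S\to E$ over $Y$.

We claim that the sequence
\begin{equation}\label{eq:exact}
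0\to\bigoplus_n(B\otimes J)\red\Gamma\to(B\otimes E)\red\Gamma\to(B\red\Gamma)\otimes S\to0
\end{equation}
is exact, even if $\Gamma$ is not an exact group. Let $D'$ be the quotient of the middle algebra by the ideal on the left. The algebra $B\red\Gamma$ acts canonically by multipliers on the middle algebra, and $S$ acts through $\Phi_{\delta_1}$. The induced actions on $D'$ commute, since $g\Phi_{\delta_1}(f)-\Phi_{\delta_1}(f)\in\bigoplus_nJ$. Their products lie in $D'$ and span a dense subspace. As $S$ is nuclear, we get a surjection $(B\red\Gamma)\otimes S\to D'$. Its composition with the natural map $D'\to(B\red\Gamma)\otimes S$ is the identity. This proves the claim.

The class $\mu(\Phi\cdot z)$ maps to $\mu(z')=0$ in the right-hand term of \eqref{eq:exact}. It therefore comes from the direct sum, and its evaluation at $n$ vanishes for all large $n$. That evaluation is $\mu(\varphi^n\cdot z)$. Since $B\otimes J$ is proper, Theorem~\ref{thm:known}(1) gives $\varphi^n\cdot z=0$. By Proposition~\ref{prop:phi}(2),
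\[
(\id_B\otimes\beta)_*z'=\beta\cdot z=(\id_B\otimes\iota)_*(\varphi^n\cdot z)=0 .
\]
Lemma~\ref{lem:bott} and Theorem~\ref{thm:known}(2) now give $z'=0$.
\end{proof}

In the expander-free case all the fields live on the same set $O$, so we can interpolate between them.

\begin{prop}\label{prop:gamma}
If $\Gamma$ is expander-free, then it has a $\gamma$-element.
\end{prop}

\begin{proof}
For $n\ge1$ put $\eps_n=1/(8n)$, and let $L_n\subset O$ be given by Proposition~\ref{prop:field} for $(n,\eps_n)$, with $U=O$. Choose increasing open sets $W_n\supset L_n$ with compact closure in $O$, and put $N_n=\bigcup_{y\in\Ball(1,n)}y\overline{W_n}$. Let $q^n$ be a field of type $(n,\eps_n,W_n,N_{n+1})$.

Both $q^n$ and $q^{n+1}$ are of type $(n,\eps_n,W_{n+1},N_{n+1})$. Hence so is
\[
q^s=(n+1-s)q^n+(s-n)q^{n+1},\qquad s\in[n,n+1].
\]
Let $\varphi^s$ be the associated family over $P_n$. At $s=n+1$ there are two definitions, using $W_{n+1}$ and $W_{n+2}$. They agree by \eqref{eq:vanish}, applied to $q^{n+1}$ with its original type, since $W_{n+2}\subset N_{n+2}$. Thus $\varphi^s_a(f)$ is continuous in $s\ge n$ for $a\in P_n$.

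By Proposition~\ref{prop:phi}(1), the homomorphisms $\varphi^s_{\delta_1}$ satisfy the hypothesis of Lemma~\ref{lem:asymp}. Let $\eta\in KK^\Gamma(S,J)$ be the resulting class. For a finite subgroup $H$, let $a$ be the uniform measure on $H$. For large $s$, the homomorphisms $\varphi^s_a$ are defined and $H$-equivariant, and they are asymptotic to $\varphi^s_{\delta_1}$. So $\res_H\eta=[\varphi^s_a]$. Evaluating the homotopy of Proposition~\ref{prop:phi}(2) at $a$ gives
\[
\res_H(\eta\otimes_J[\iota])=\res_H[\beta].
\]
By Lemma~\ref{lem:bott} and Theorem~\ref{thm:known}(3), there is $\alpha\in KK^\Gamma(J,S)$ with $\alpha\otimes_S[\beta]=[\iota]$. Since $\res_H[\beta]$ is invertible, $\res_H(\eta\otimes_J\alpha)=1$. Under Bott periodicity, $\eta\otimes_J\alpha$ becomes a $\gamma$-element that factors through $C_0(\R)\otimes J$.
\end{proof}

\section{Ghost projections}\label{sec:ghost}

In this section we show that the geometric conditions are necessary. Let $\cK$ be the algebra of compact operators on $\ell^2(\N)$, with matrix units $e_{ij}$. We consider separable invariant $C^*$-subalgebras $B$ with
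\[
I:=\bigoplus_nc_0(\Gamma,\cK)\ \subset\ B\ \subset\ \prod_nc_0(\Gamma,\cK),
\]
where $\Gamma$ acts by translation. Let $\pi\colon B\to B/I$ be the quotient map. We make three observations.

First, $c_0(\Gamma,\cK)\red\Gamma$ is the algebra $\cK'$ of compact operators on $\ell^2(\Gamma)\otimes\ell^2(\N)$, and the evaluations $\ev_n$ embed $B\red\Gamma$ into $\prod_n\cK'$. Call a sequence $(T_n)\in\prod_n\cK'$ \emph{approximable} if it is a uniform limit of bounded sequences of finite rank operators, each sequence having uniformly bounded propagation in $\Gamma$. Finitely many approximable sequences always lie in $B\red\Gamma$ for a suitable separable $B$: take the algebra generated by $I$ and the translates of the Fourier coefficients of countably many approximants.

Second, suppose that $(T_n)\in B\red\Gamma$ is a \emph{ghost}, meaning that its matrix entries satisfy $\sup_{x,y}\|T_n(x,y)\|\to0$. Then all its Fourier coefficients lie in $I$, so its image in $(B/I)\red\Gamma$ is zero.

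Third, the evaluations induce a $*$-homomorphism from the \emph{maximal} crossed product of $B/I$ to $\prod\cK'/\bigoplus\cK'$. Composing with the maximal assembly map, we obtain
\[
\rho\colon\Ktop_0(\Gamma;B/I)\to K_0\Big(\prod\cK'\big/\bigoplus\cK'\Big)=\prod\Z\big/\bigoplus\Z .
\]
By naturality,
\begin{equation}\label{eq:rank}
\rho(\pi_*z)=\big[(\operatorname{rank}\,(\ev_n)_*\mu_B(z))_n\big]\qquad\text{for }z\in\Ktop_0(\Gamma;B).
\end{equation}

For a probability measure $\nu$ on $\Gamma$, let $p_\nu$ be the rank one projection onto $\sqrt\nu\in\ell^2(\Gamma)$. Its matrix entries are at most $\max_x\nu(x)$.

\begin{lem}\label{lem:approx}
If $\nu$ is $(r,\lambda)$-expanding and $m\ge1$, then $p_\nu$ is within $(1-\lambda/4)^m$ of a finite rank contraction of propagation at most $mr$.
\end{lem}

\begin{proof}
On $\ell^2(\supp\nu)$, let $\Delta$ have entries $\delta_{xy}-w(x,y)/\sqrt{\nu(x)\nu(y)}$. Then $\langle\Delta(f\sqrt\nu),f\sqrt\nu\rangle=\frac12\cE_w(f)$. So the kernel of $\Delta$ is spanned by $\sqrt\nu$, and the rest of its spectrum lies in $[\lambda/2,2]$. Take $(1-\Delta/2)^m$, extended by zero.
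\end{proof}

\begin{prop}\label{prop:nosplit}
If the assembly maps have natural left inverses $\kappa_B$, then $\Gamma$ is expander-free.
\end{prop}

\begin{proof}
Otherwise there are $(r,\lambda)$-expanding measures $\nu_n$ with $\max_x\nu_n(x)\to0$. By Lemma~\ref{lem:approx}, $p=(p_{\nu_n}\otimes e_{00})_n$ is a ghost projection in $B\red\Gamma$ for a suitable $B$. Put $z=\kappa_B[p]$. Then $\pi_*z=\kappa_{B/I}(0)=0$.

On the other hand, $c_0(\Gamma,\cK)$ is proper, so $\kappa$ is the inverse of $\mu$ for this algebra. By naturality $(\ev_n)_*\mu_B(z)=(\ev_n)_*[p]$, which has rank one for every $n$. This contradicts \eqref{eq:rank}.
\end{proof}

\begin{prop}\label{prop:noinj}
If $\Gamma$ contains an expander chain, then for some separable $\Gamma$-$C^*$-algebra the kernel of the assembly map contains an element of infinite order.
\end{prop}

\begin{proof}
Choose $(r,\lambda)$-chains $\nu_{n,0},\dots,\nu_{n,k_n}$ with $\max_x\nu_{n,k_n}(x)\to0$. After translation, $\nu_{n,0}=\delta_1$. Write $p_{n,i}$ for the associated projections. We have
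\[
c_{n,i}:=\langle\sqrt{\nu_{n,i}},\sqrt{\nu_{n,i-1}}\rangle\ge\sum_x\min(\nu_{n,i}(x),\nu_{n,i-1}(x))\ge\lambda .
\]
So by Lemma~\ref{lem:approx} the sequences
\[
e=(p_{n,0}\otimes e_{00})_n,\quad p=(p_{n,k_n}\otimes e_{k_nk_n})_n,\quad u=\Big(\sum_{i=1}^{k_n}c_{n,i}^{-1}\,p_{n,i}\,p_{n,i-1}\otimes e_{i,i-1}\Big)_n
\]
are approximable. Choose $B$ so that they lie in $B\red\Gamma$. The element $u$ is a partial isometry, and
\[
u^*u+p=\Big(\sum_{i=0}^{k_n}p_{n,i}\otimes e_{ii}\Big)_n=uu^*+e,
\]
where both sides are orthogonal sums. Hence $[e]=[p]$ in $K_0(B\red\Gamma)$.

The equivariant $*$-homomorphism $c_0(\Gamma)\to B$, $\delta_x\mapsto(\delta_x\otimes e_{00})_n$, defines a class $z\in\Ktop_0(\Gamma;B)$ with $\mu_B(z)=[e]$. By \eqref{eq:rank}, $\rho(\pi_*z)=[(1,1,\dots)]$, so $\pi_*z$ has infinite order. But $\mu_{B/I}(\pi_*z)$ is the image of $[p]$, which is zero because $p$ is a ghost.
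\end{proof}

\section{The proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:gamma}]
By Proposition~\ref{prop:weak}, condition (1) says that $\Gamma$ is expander-free. So (1) implies (2) by Proposition~\ref{prop:gamma}, and (3) implies (1) by Proposition~\ref{prop:nosplit}.

That (2) implies (3) is Kasparov's argument. Write $\gamma=\eta\otimes_D\alpha$ with $D$ proper. By Theorem~\ref{thm:known}, $\gamma_*$ is an automorphism of $\Ktop_*(\Gamma;B)$ and $\mu_{B\otimes D}$ is bijective. Then $\gamma_*^{-1}\circ\alpha_*\circ\mu_{B\otimes D}^{-1}\circ\eta_*$ is a natural left inverse of $\mu_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Proposition~\ref{prop:injective} shows that (1) implies (2), which clearly implies (3). Proposition~\ref{prop:noinj} shows that (3) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HH}]
By Proposition~\ref{prop:CAT0} and Lemma~\ref{lem:pullback}, $\Gamma$ is expander-free. Now apply Proposition~\ref{prop:gamma} and Theorem~\ref{thm:gamma}.
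\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A geometrically discrete group acts properly and isometrically on the Hilbert-Hadamard space of $L^2$-Riemannian metrics \cite[Section~4]{GWY}. So (1) follows from Theorem~\ref{thm:HH}.

A coarse embedding between countable groups has uniformly finite fibers. It sends $(r,\lambda)$-expanding measures to $(r',\lambda)$-expanding ones, does not decrease the overlaps $\sum\min(\nu,\nu')$, and multiplies $\max_x\nu(x)$ by at most a constant. So (2) follows from Theorems~\ref{thm:gamma} and~\ref{thm:inj}.

Part (3) follows from Theorem~\ref{thm:inj} and Proposition~\ref{prop:lacunary}.
\end{proof}

\section{Appendix: weak embeddings and lacunary hyperbolic groups}

We first compare expanding measures with ordinary expanders. The proof is the standard degree reduction by a replacement product.

\begin{prop}\label{prop:weak}
A countable group is expander-free if and only if it contains no weakly embedded expander.
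\end{prop}

\begin{proof}
Given a weakly embedded expander, add loops to make the graphs regular of a common degree. The uniform measure on oriented edges is then a weight with uniform marginal. Pushing forward gives $(r,\lambda)$-expanding measures on $\Gamma$, for fixed $r$ and $\lambda$, whose largest atoms tend to zero.

Conversely, let $\nu$ be $(r,\lambda)$-expanding with weight $w$. We may assume that $w$ takes rational values. Indeed, changing each value by a factor between $1/2$ and $2$ at most doubles the atoms of $\nu$, and replaces $\lambda$ by $\lambda/4$. Let $k$ be a common denominator and put
\[
X=\{(x,y,i):1\le i\le kw(x,y)\},\qquad h(x,y,i)=x,\qquad\tau(x,y,i)=(y,x,i).
\]
The map $h$ sends the uniform measure on $X$ to $\nu$. On each fiber of $h$ place a connected graph, with an absolute bound on the degree and an absolute lower bound on the spectral gap. Such graphs exist in every cardinality. Also join each $z\in X$ to $\tau z$. The resulting graph has bounded degree, and $h$ is $r$-Lipschitz.

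For $f\colon X\to\R$, let $\cE(f)$ be $1/k$ times the sum of $|f(z)-f(z')|^2$ over the edges. Let $\bar f$ be the function on $\supp\nu$ obtained by averaging over fibers. In the norm of the uniform probability measure on $X$, we have $\|f-\bar f\circ h\|^2\le C\cE(f)$ for an absolute constant $C$. Moreover,
\[
\cE_w(\bar f)^{1/2}=\|\bar f\circ h-\bar f\circ h\circ\tau\|\le\|f-f\circ\tau\|+2\|f-\bar f\circ h\| .
\]
Hence $\Var(f)=\|f-\bar f\circ h\|^2+\Var_\nu(\bar f)\le C'\lambda^{-1}\cE(f)$ for an absolute constant $C'$. Applying this construction to measures whose largest atoms tend to zero gives a weakly embedded expander.
\end{proof}

A finitely generated group is \emph{lacunary hyperbolic} if one of its asymptotic cones is an $\R$-tree \cite{OOS}.

\begin{prop}\label{prop:lacunary}
A lacunary hyperbolic group contains no expander chain.
\end{prop}

\begin{proof}
Use a word metric. Let $d_n\to\infty$ be a scaling sequence which, together with an ultrafilter, gives an $\R$-tree. Suppose that the terms of $(r,\lambda)$-chains have unbounded radius, and put $\sigma=r/\sqrt\lambda$.

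Let $\nu,\nu'$ be consecutive terms of a chain and let $f=d(x,\cdot)$. By Lemma~\ref{lem:basic}(1), both $\nu(f)$ and $\nu'(f)$ are within $\sigma/\sqrt\lambda$ of the average of $f$ with respect to $\min(\nu,\nu')$. So consecutive radii differ by a bounded amount. We can therefore choose $(r,\lambda)$-expanding measures $\nu_n$ with $\rad\nu_n=d_n+O(1)$. Translate them so that the infimum defining the radius is attained at $1$.

By Chebyshev's inequality, the shell $\Sigma_n=\{y:0.9d_n\le d(1,y)\le1.1d_n\}$ has measure $1-O(d_n^{-2})$. It has at most $e^{cd_n}$ points, for some $c>0$. So the points $y\in\Sigma_n$ with $\nu_n(y)\ge e^{-2cd_n}$ have total measure $1-o(1)$.

Consider the lazy reversible random walk associated to the weight of $\nu_n$. Its steps have length at most $r$, and its spectral gap is at least $\lambda/4$. Let $T_n=\lceil8cd_n/\lambda\rceil$. The stationary walk leaves $\Sigma_n$ within $T_n$ steps with probability $O(1/d_n)$. Hence there is $y_n\in\Sigma_n$ with $\nu_n(y_n)\ge e^{-2cd_n}$ from which this probability is $o(1)$. Started at $y_n$, the walk at time $T_n$ has distribution within $\nu_n(y_n)^{-1/2}(1-\lambda/4)^{T_n}=o(1)$ of $\nu_n$ in $\ell^1$. So the set $G_n$ of points reachable from $y_n$ inside $\Sigma_n$, in at most $T_n$ steps of length at most $r$, has measure $1-o(1)$.

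Let $o_n$ lie on a geodesic from $1$ to $y_n$, at distance $\lfloor d_n/2\rfloor$ from $1$. Let $y'_n\in G_n$ be a point farthest from $o_n$. In the asymptotic cone, the limits $y$ and $y'$ are joined by a path that stays at distance at least $0.9$ from the base point. As the cone is a tree, the geodesics from the base point to $y$ and to $y'$ share an initial segment of length at least $0.9$. So the limit of $o_n$ is within $0.6$ of $y'$. Thus $G_n\subset\Ball(o_n,0.7d_n)$ for infinitely many $n$. For these $n$, Lemma~\ref{lem:basic}(2) gives $\rad\nu_n\le0.7d_n+O(1)$, a contradiction.
\end{proof}

\end{document}
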